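\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\sech}{sech}

\title[Perturbations of the Korteweg--de Vries equation]{Long-time asymptotics for nonintegrable perturbations of the Korteweg--de Vries equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We determine the long-time behaviour, on the whole line, of solutions to $q_t=6qq_x-q_{xxx}+g(q)_x$, where $g$ is small and vanishes to a fixed high order at the origin. Every solution starting in a given bounded set of smooth localized data is the sum of finitely many solitary waves, an exact soliton-free solution of the Korteweg--de Vries equation, and an error that decays in weighted Sobolev norms. Any number of solitons and a zero-energy resonance are allowed. For small data, $g$ need not be small. This extends the perturbation theory of Deift and Zhou to an equation with solitons.
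\end{abstract}
\maketitle

\section{Introduction}
Scattering theory and the nonlinear steepest descent method \cite{DZ} give a detailed picture of the Korteweg--de Vries (KdV) flow at large times. Decaying data produce solitons, a Painlev\'e region, a modulated elliptic wave called the \emph{collisionless shock}, and a dispersive tail (see \cite{AS}, \cite{DVZ}, \cite{ES}, \cite{GrT}). For steplike data the elliptic wave fills a whole sector \cite{EGKT}. Piorkowski \cite{P} justified the asymptotics there by comparing two vector Riemann--Hilbert (R-H) problems directly, without an invertible model matrix. All these results use exact integrability. Since the KdV equation is only an approximate model, one would like to know whether they survive a change of the nonlinearity,
\begin{equation}\label{gkdv}
q_t=6qq_x-q_{xxx}+g(q)_x .
\end{equation}

A formal perturbation theory goes back to \cite{KM}. The rigorous theory was started by Deift and Zhou \cite{DZp}, who treated the defocusing nonlinear Schr\"odinger (NLS) equation with a small higher order term (see \cite{CLT} for the defocusing modified KdV equation). There solutions decay uniformly, so the perturbation eventually becomes negligible. On a soliton it never does. In \cite[Problem 12]{D}, Deift asks for the long-time asymptotics of such perturbations near multi-solitons, for the focusing NLS equation and similar systems.

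For generalized KdV equations, asymptotic stability of solitary waves and of well separated trains is known in regions $x>\beta t$, $\beta>0$ (see \cite{MM}, \cite{MMT}, \cite{PW}). The radiation behind one soliton has been described, for small perturbations, when the nonlinearity is quartic \cite{T} or cubic \cite{GPR}. A quadratic term is much stronger: even for small data, linear decay is only guaranteed on a finite time scale \cite{IKT}. For nonintegrable equations with such a term we know only of local decay results such as \cite{MP}.

In this paper we solve the KdV version of Deift's problem for perturbations of high order. There is an absolute constant $p$ such that, if $g(u)=O(u^p)$ and $g$ is small, then solutions of \eqref{gkdv} with smooth localized data satisfy
\begin{equation}\label{intro}
q(x,t)=\sum_{j=1}^N Q_{c_j}(x-c_jt-x_j)+q^{\mathrm{KdV}}(x,t)+O(t^{-6})
\end{equation}
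uniformly on $\R$, and in a weighted Sobolev norm (Theorem \ref{main}). Here the $Q_c$ are solitary waves of \eqref{gkdv}, and $q^{\mathrm{KdV}}$ is an exact, uniformly decaying KdV solution. The data may be large and need not be generic. If $g$ vanishes to infinite order, the error decays faster than any power, so all the asymptotic regions for decaying data persist. The value of $p$ given by our proof is very large, and steplike data are not covered.

The main obstacle is the edge $k=0$ of the continuous spectrum. The reflection coefficient generically has modulus one there, whereas \cite{DZp} relies on $\sup|R|<1$. The perturbation may also create an arbitrarily small soliton at an arbitrarily late time. We therefore prove two estimates for the KdV flow that are uniform across this threshold. One is a decay estimate, which follows from a virial identity and the Miura substitution. The other is H\"older dependence on the data, with a constant linear in $t$. As in \cite{P}, it comes from comparing two vector R-H solutions directly; here we use their determinant. The solitary waves are handled by the method of Pego and Weinstein \cite{PW}.

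Section 2 collects the background, and Section 3 proves the two uniform estimates. Section 4 treats trains of solitary waves. Section 5 states and proves the main result, and Section 6 discusses its limits. Some auxiliary proofs are placed in two appendices.

\section{Preliminaries}
\subsection{Initial data}
Let $\Sc$ be the real Schwartz space. For $b>0$ let $\Sc_b$ be the Fr\'echet space of all $u$ with $u,\E^{bx}u\in\Sc$. Its bounded sets are relatively compact. For $n,t\ge1$ put
\[
\|u\|_{n,t}=\|u\|_{H^{2n}}+t^{-n}\|\jb x^nu\|_2 ,
\]
and let $Z_n$ be the space with norm $\|\cdot\|_{n,1}$. By H\"older's inequality,
\begin{equation}\label{interp}
\|u\|_{Z_m}\le C\|u\|_2^{1/(m+1)}\|u\|_{Z_{m+1}}^{m/(m+1)} .
\end{equation}
With the absolute constant $\theta\in(0,1)$ of Theorem \ref{stab}, we fix
\[
\alpha=\tfrac1{20},\qquad \delta=\tfrac1{200},\qquad K=200\,\theta^{-2},
\]
and an integer $p$ with $\delta(p-3)\ge K+2$. We assume
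\begin{equation}\label{g}
g\in C^\infty(\R),\qquad g^{(j)}(0)=0\quad(j<p),\qquad \sup|g^{(p)}|\le\eps\le1,
\end{equation}
and write $f(u)=3u^2+g(u)$. The KdV flow is denoted by $\Phi_t$.

We use the classical Cauchy theory \cite{K}. For data in a bounded subset of $H^1$ and small $\eps$, conservation of the $L^2$ norm and of the energy bounds the solution in $H^1$, independently of $g$. Solutions with data in $\Sc_b$ are then global for $t\ge0$ and stay in $\Sc_b$. On compact time intervals they tend to $\Phi_tq_*$ as $q(0)\to q_*$ in $\Sc_b$ and $\eps\to0$, both in $Z_7$ and in the norms $\|\E^{ax}\cdot\|_{H^1}$, $0<a<b$.

The KdV solitons are $Q^0_c(x)=-\frac c2\sech^2(\sqrt c\,x/2)$, and we set $Q_0^0=0$. For $c$ in a compact subset of $(0,\infty)$ and small $\eps$, the implicit function theorem gives even solutions $Q_c$ of $Q''=cQ+f(Q)$ with
\[
|\partial_x^i\partial_c^j(Q_c-Q^0_c)|\le C\eps\,\E^{-\sqrt c|x|/2},\qquad i\le20,\ j\le2 .
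\]
The scaling $q\mapsto\lambda^2q(\lambda x,\lambda^3t)$ multiplies $\eps$ by $\lambda^{4-2p}$. Hence $Q_c$ also exists for all small $c$, and
\begin{equation}\label{smallQ}
\|Q_c-Q_c^0\|_2\le Cc^{p-2}.
\end{equation}

We shall need the forced equation
\begin{equation}\label{forced}
u_t=f(u)_x-u_{xxx}+h
\end{equation}
and Kato's identity for it. With $G(u)=\int_0^usf'(s)\,ds=O(u^3)$, this reads
\begin{equation}\label{kato}
\frac d{dt}\int\chi u^2=\int(\chi_t+\chi_{xxx})u^2-3\chi_xu_x^2-2\chi_xG(u)+2\chi uh .
\end{equation}
The following bounds are proved in Appendix A.

\begin{lemma}\label{apriori}
The following hold with constants depending only on $n$ and $M$ (and on $g$ in \textup{(ii)} if $n>7$).
\begin{enumerate}[(i)]
\item If $\|u\|_{n,t}\le M$, then $\|\Phi_su\|_{n,t}\le C$ for $|s|\le t$.
\item Let $u\in C([t_0,t_1],\Sc)$ solve \eqref{forced} with $\|u(t_0)\|_{n,t_0}\le M$, $\int\|h\|_{Z_n}dt\le M$ and $\|u(t)\|_\infty\le t^{-\delta}$. If $t_0$ is large, or if $\|u_x\|_\infty\le M$, then $\|u(t)\|_{n,t}\le C$.
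\item If $u_t-6uu_x+u_{xxx}=e$, and $u$ and $v$ have $H^2$ norm at most $M$, then for $t\le s\le t+1$
\[
\|u(s)-\Phi_{s-t}v\|_2\le C\|u(t)-v\|_2+C\int_t^s\|e\|_2 .
\]
\end{enumerate}
\end{lemma}

\subsection{Scattering transform}
For the facts recalled here see \cite{DT}, \cite{GrT}. Let $w\in\Sc$, $q=\Phi_tw$ and $L(q)=-\partial_x^2+q$. We normalize the Jost solutions of $L\psi=k^2\psi$ by $\psi^\pm\sim\E^{\pm\I\vartheta}$ as $x\to\pm\infty$, where $\vartheta=kx+4k^3t$. Then
\begin{equation}\label{lax}
\psi^\pm_t=(2q+4k^2)\psi^\pm_x-q_x\psi^\pm .
\end{equation}
For real $k$ we have $T\psi^-=\overline{\psi^+}+R\psi^+$, where $T,R$ do not depend on $t$ and $|T|\le1$. The potential is \emph{nonresonant} if $\psi^\pm$ are linearly independent at $k=0$, or equivalently if $|R(0)|=1$. The solution of the vector R-H problem is
\[
m=\big(T\psi^-\E^{\I\vartheta},\ \psi^+\E^{-\I\vartheta}\big)=(1,1)+\frac{(1,-1)}{2\I k}\int_x^\infty q+O(k^{-2}),\qquad \operatorname{Im}k\ge0 .
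\]
It is continuous up to $\R$. If $-\kappa^2$ is an eigenvalue, then $T\psi^-$ has a simple pole at $\I\kappa$ with residue $\I\nu^2\psi^+$, where $\nu^{-1}=\|\psi^+(\I\kappa)\|_2$ does not depend on $t$. On bounded subsets of $Z_6$ one has
\begin{equation}\label{basic}
|R(k)|\le C\jb k^{-10},\qquad |\psi^\pm(k,x,0)|\le C\jb x\,|\E^{\pm\I kx}| .
\end{equation}

\begin{lemma}\label{jost}
Let $\|w\|_{Z_6}\le M$ and $X\ge1$. If $k$ is real, or $k=\I\kappa$ with $0\le\kappa\le1/(8X)$, then $|\psi^\pm(k,x,t)|\le C\jb k^4X^2$ for $|x|\le X$ and $0\le t\le X$.
\end{lemma}
\begin{proof}
The function $\rho=|\psi^\pm|^2$ satisfies $\rho_{xxx}=4(q-k^2)\rho_x+2q_x\rho$. With \eqref{lax} this gives
\[
\rho_t=(2\rho_{xx}-6q\rho+12k^2\rho)_x .
\]
Put $\ell=(1+|k|^2)X$. The logarithmic derivative of $\int\rho\sech(x/\ell)\,dx$ is $O(1/X)$. By \eqref{basic} the integral is therefore $O(\ell^3)$ for $0\le t\le X$. Now use $\rho(x)\le C\jb k^2\int_{x-1}^{x+1}\rho$.
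\end{proof}

\subsection{Removal of solitons}
If $u\in\Sc$ and $L(u)$ has lowest eigenvalue $-\kappa^2$, with normalized eigenfunction $\varphi$, put
\[
\Dc u=u-2\partial_x^2\log\int_x^\infty\varphi^2 .
\]
This is the double commutation of \cite{GT}. It deletes the eigenvalue $-\kappa^2$. It preserves the left reflection coefficient, the other eigenvalues and their left norming constants, so it commutes with $\Phi_t$. The trace formula of \cite{ZF} gives
\begin{equation}\label{trace}
\|\Dc u\|_2^2=\|u\|_2^2-\tfrac{16}3\kappa^3=\|u\|_2^2-\|Q^0_{4\kappa^2}\|_2^2 .
\end{equation}
The next two lemmas are versions of the classical soliton resolution (cf.~\cite{ES}). They are proved in Appendix B.

\begin{lemma}\label{removal}
\textup{(i)} For $n\ge6$, $\Dc u$ stays bounded in $Z_n$ if $u$ does and $\kappa$ stays away from zero.

\textup{(ii)} Let $u(t)\in\Sc$ be bounded in $H^1$, let $Q=Q^0_c(\cdot-ct-x_0)$, and let $c'<c$. Suppose $\|u(t)-Q\|_{L^2(c't,\infty)}$ decays exponentially. Suppose also that a fixed neighbourhood of $-c/4$ contains no spectrum of $L(u(t))$ other than the lowest eigenvalue. Then $\Dc u(t)$ is defined for large $t$, $\kappa^2\to c/4$, and $\|\Dc u(t)-u(t)+Q\|_2$ decays exponentially.
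\end{lemma}

\begin{lemma}\label{reference}
Let $q_*\in\Sc_b$ have eigenvalues $-c_j^*/4$, $j=1,\dots,N_*$, and fix $\beta$ with $0<\beta<c_1^*<\dots<c_{N_*}^*$. There are $x_j^*\in\R$ and $w_*\in\Sc$, with $L(w_*)\ge0$ and the same $|R|$ as $q_*$, such that
\[
r_*(t)=\Phi_tq_*-\sum_jQ^0_{c_j^*}(\cdot-c_j^*t-x_j^*)
\]
has the following property. For every small $a>0$, both $\|\E^{a(x-\beta t)}r_*(t)\|_{H^1}$ and $\|r_*(t)-\Phi_tw_*\|_2$ decay exponentially.
\end{lemma}

\section{Uniform estimates for the KdV flow}
Let $\mathcal B_M$ be the set of $w\in\Sc$ with $\|w\|_{Z_6}\le M$ for which $L(w)$ has at most one eigenvalue $-\kappa^2$. We set $\kappa=0$ if there is none. The constants in the next two theorems depend only on $M$.

\subsection{Decay}
\begin{theorem}\label{decay}
For $w\in\mathcal B_M$ there is a function $y(t)$ such that
\[
\|\Phi_tw-Q^0_{4\kappa^2}(\cdot-y(t))\|_\infty\le Ct^{-\alpha},\qquad t\ge1 .
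\]
Where $Ct^{-\alpha}\le\kappa^4$, it is of class $C^1$ and $\dot y\ge3\kappa^2$.
\end{theorem}
\begin{proof}
\emph{Step 1.} Suppose $L(w)\ge0$, and assume only $\|w\|_{Z_5}\le M$. We show that $q=\Phi_tw$ satisfies
\begin{equation}\label{nosol}
\|q(t)\|_{W^{2,\infty}}\le Ct^{-\alpha}.
\end{equation}
The solution $\psi^+(0,x,t)$ is positive and asymptotically affine at $-\infty$. Its logarithmic derivative $v$ is $O(1/|x|)$ together with its derivatives, and by \eqref{lax}
\[
q=v_x+v^2,\qquad v_t=6v^2v_x-v_{xxx}.
\]
We have $\|v\|_2^2=\int q\le C$, and evaluating at an extremum gives $\|v\|_\infty^2\le\|q\|_\infty$. Hence $\|v\|_{H^{11}}\le C$. The conserved energy is
\[
H=\int q_x^2+2q^3=\int v_{xx}^2+10v^2v_x^2+2v^6 .
\]
In analogy with the pseudo-conformal law for NLS, put
\[
F=\int x^2q+6t\int xq^2+9t^2H+4t\int v^3,\qquad V=\int4v^2v_x^2+v^6 .
\]
The time derivatives of $\int x^2q$, $\int xq^2$ and $\int v^3$ are $-6\int xq^2$, $-\int(3q_x^2+4q^3)$ and $-3\int v_x^3$. Therefore
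\begin{equation}\label{virial}
\dot F=12t\int(q^3-v_x^3)+4\int v^3=12t\int(3v^2v_x^2+v^6)+4\int v^3\le12tV+C .
\end{equation}

Next we bound $F$ from below for $t\ge1$. Let $\ell=t^{3/2}$. Choose an odd function $\omega$ that equals $x$ on $[0,\ell]$ and is constant on $[2\ell,\infty)$, with $0\le\omega'\le1$ and $|\omega''|\le C/\ell$. For $B=v_{xx}-v^3$, integration by parts gives
\begin{gather*}
\int(\omega v-\omega')^2=\int\omega^2q+\int\omega'^2,\qquad \int B^2=H-V,\\
-\int(\omega v-\omega')B=\int\omega q^2+O(1).
\end{gather*}
By Lemma \ref{apriori}(i), $\|\jb x^5q\|_2\le Ct^5$. So replacing $\omega$ by $x$ in $\int\omega^2q+6t\int\omega q^2$ costs $O(t^{5/4})$. It follows that
\[
0\le\int(\omega v-\omega'-3tB)^2\le F-9t^2V+Ct^{3/2}.
\]
With \eqref{virial} this gives $\dot F\le\frac4{3t}F+Ct^{1/2}$. Thus $F\le Ct^{3/2}$ and $V\le Ct^{-1/2}$. Now $\|v\|_\infty^5\le5\int v^4|v_x|\le CV$, so $\|v\|_\infty\le Ct^{-1/10}$. Interpolation with the bound in $W^{6,\infty}$ gives $\|v\|_{W^{3,\infty}}\le Ct^{-1/20}$, which implies \eqref{nosol}.

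\emph{Step 2.} Let $\kappa>0$, and now let $v$ be the logarithmic derivative of the eigenfunction. Then $q=v_x+v^2-\kappa^2$. The Darboux transform $\tilde q=-v_x+v^2-\kappa^2$ is a KdV solution without eigenvalues (cf.~\cite[Sect.~3]{DT}), and
\begin{equation}\label{darboux}
q+\tilde q=2(v^2-\kappa^2),\qquad v_t=\big((2\tilde q-4\kappa^2)v+\tilde q_x\big)_x .
\end{equation}
At $t=0$ we have $v^2\le\kappa^2+\|w\|_\infty$. The Volterra equations for $\psi^\pm$ give $|v\pm\kappa|\le C\big|\int_x^{\pm\infty}|w|\big|$ for $\pm x\ge C$, uniformly in $\kappa$. By Hardy's inequality and the Riccati equation, $\|\tilde q(0)\|_{Z_5}\le C$. So \eqref{nosol} holds for $\tilde q$.

Put $e=\|\tilde q(t)\|_\infty$. Since $v^2\le\kappa^2+e$, the claim holds with any $y$ if $e\ge\kappa^2/2$. Otherwise $v_x<0$ at every zero of $v$. As $v\to\mp\kappa$ at $\pm\infty$, there is exactly one zero $y(t)$. Comparison in the equation $v_x=v^2-\kappa^2-\tilde q$ gives
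\[
\kappa_-\tanh(\kappa_-|x-y|)\le|v|\le\kappa_+\tanh(\kappa_+|x-y|),\qquad\kappa_\pm^2=\kappa^2\pm e .
\]
Hence $v^2=\kappa^2\tanh^2\kappa(x-y)+O(e)$, and \eqref{darboux} gives the estimate. Finally,
\[
\dot y=-\frac{v_t}{v_x}=4\kappa^2-2\tilde q+\frac{\tilde q_{xx}}{\kappa^2+\tilde q}\qquad\text{at }x=y .\qedhere
\]
\end{proof}

\subsection{Comparison of Riemann--Hilbert solutions}
\begin{theorem}\label{stab}
There is an absolute constant $\theta\in(0,1)$ such that for $w_1,w_2\in\mathcal B_M$, $\tau\ge1$ and $s,t\in[0,\tau]$,
\[
\|\Phi_tw_1-\Phi_tw_2\|_2\le C\tau\,\|\Phi_sw_1-\Phi_sw_2\|_2^\theta .
\]
\end{theorem}
\begin{proof}
Write $q_j=\Phi_tw_j$ and $D=\frac12\int_x^\infty(q_1-q_2)$. The determinant of the two R-H solutions is
\[
T_1\psi_1^-\psi_2^+-T_2\psi_2^-\psi_1^+=\frac{2D}{\I k}+O(k^{-2}).
\]
On $\R$ it equals $(R_1-R_2)\psi_1^+\psi_2^+$ plus an odd function of $k$. The residue theorem gives
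\begin{equation}\label{diff}
\begin{split}
-D&=I+\nu_1^2(\psi_1^+\psi_2^+)(\I\kappa_1)-\nu_2^2(\psi_1^+\psi_2^+)(\I\kappa_2),\\
I&=\frac1{2\pi}\int_\R(R_1-R_2)\psi_1^+\psi_2^+\,dk,
\end{split}
\end{equation}
where $\nu_j=0$ if $\kappa_j=0$. Integrating the derivative of the Wronskian of $\psi_1^-$ and $\psi_2^-$ gives, at any time,
\begin{equation}\label{wronski}
2\I k(R_1-R_2)=T_1T_2\int(q_1-q_2)\psi_1^-\psi_2^-\,dx .
\end{equation}
Identities of this kind are classical (cf.~\cite{CD}).

Let $J$ be a large absolute constant and $\theta=1/J$. Put $d=\|q_1(s)-q_2(s)\|_2$ and $\Lambda=d^{-\theta}$. The $L^2$ norms are bounded, so we may assume that $\Lambda/\tau$ is large. It suffices to prove
\begin{equation}\label{goal}
|D(x,t)|\le C\Lambda^{-4},\qquad|x|\le2\Lambda^2 .
\end{equation}
Indeed, $D_{xx}$ is bounded, so \eqref{goal} gives $|q_1-q_2|\le C\Lambda^{-2}$ for $|x|\le\Lambda^2$. Together with $\|xq_j\|_2\le C\tau$ this yields $\|q_1(t)-q_2(t)\|_2\le C/\Lambda$.

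\emph{The integral.} By \eqref{wronski} at time $s$, Lemma \ref{jost} and Lemma \ref{apriori}(i),
\[
|k||R_1-R_2|\le C\jb k^8\|(\tau+|x|)^5(q_1-q_2)(s)\|_2\le C\jb k^8\tau^5d^{1/6}.
\]
Take the geometric mean of this bound and \eqref{basic}, with weights $\frac1{20}$ and $\frac{19}{20}$. Then $\int\jb k^8|R_1-R_2|\,dk\le C\tau d^{1/120}$. By Lemma \ref{jost}, at all times in $[0,\tau]$,
\begin{equation}\label{cont}
|I|\le CX^4\tau d^{1/120},\qquad|x|\le X,\quad X\ge\tau .
\end{equation}

\emph{Small eigenvalues.} Suppose $\kappa_1,\kappa_2\le2\Lambda^{-12}$. Since $\psi_j^+(\I\kappa_j,x,0)\ge\frac12\E^{-\kappa_jx}$ for $x\ge C$, we have $\nu_j^2\le C\kappa_j$. By Lemma \ref{jost} with $X=2\Lambda^2$, the residue terms in \eqref{diff} are $O(\Lambda^{-12}\Lambda^8)$. With \eqref{cont} this proves \eqref{goal}.

\emph{Other eigenvalues.} The min-max principle gives $|\kappa_1^2-\kappa_2^2|\le Cd$. So in the remaining case $\kappa_1,\kappa_2\ge\Lambda^{-12}$, and $\lambda=\kappa_1/\kappa_2$ satisfies $|\lambda-1|\le C\Lambda^{24}d$. Replace $q_2$ by $\lambda^2q_2(\lambda x,\lambda^3t)$. On $[0,\tau]$ this changes $q_2$ by at most $C\tau|\lambda-1|$ in $L^2$. We may thus assume $\kappa_1=\kappa_2=\kappa$, with the same $\Lambda$ and with $d\le C\Lambda^{25-J}$.

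The residue terms now add up to $\Gamma\varphi_1\varphi_2$. Here $\varphi_j$ are the positive normalized eigenfunctions, which are uniformly bounded, and $\Gamma=\nu_1/\nu_2-\nu_2/\nu_1$ is constant. We estimate $\Gamma$ at time $s$. We have $\|(L(q_1)+\kappa^2)\varphi_2\|_2\le Cd$, and the spectral gap is $\kappa^2$, so $\int\varphi_1\varphi_2\ge\frac34$. Let $X=\Lambda^{26}$, and let $\omega$ be a cutoff equal to $0$ for $|x|\le X/2$ and to $1$ for $|x|\ge X$. The eigenvalue equation gives
\[
\kappa^2\int\omega^2\varphi_1^2\le\int(\omega'^2+\omega^2|q_1|)\varphi_1^2\le C\tau/X .
\]
Hence $\int_{-X}^X\varphi_1\varphi_2\ge\frac12$. Also $|D(x,s)|\le\|q_1(s)-q_2(s)\|_1\le C\tau d^{1/2}$. Integrating \eqref{diff} over $[-X,X]$ gives $|\Gamma|\le CX^5\tau d^{1/120}\le C\Lambda^{-4}$ if $J$ is large. Then \eqref{diff} at time $t$ proves \eqref{goal}.
\end{proof}

\subsection{Approximate solutions}
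Fix $w_*\in\Sc$ with $L(w_*)\ge0$. Its solutions $\psi^\pm(0,\cdot,0)$ are positive. For $w$ near $w_*$ in $Z_6$ they remain positive on $\R_\pm$, so $L(w)$ with a Dirichlet condition at $0$ is nonnegative. Hence there is a $\varrho>0$ such that $L(w)$ has at most one eigenvalue if $\|w-w_*\|_{Z_6}\le\varrho$.

\begin{proposition}\label{shadow}
Let $t_0$ be large in terms of $w_*$ and $M$. Suppose that $u(t)\in\Sc$, $t_0\le t\le t_1$, satisfy $\|u(t)\|_{7,t}\le M$ and
\[
\|u(t_0)-\Phi_{t_0}w_*\|_2\le t_0^{-K},\qquad\|u(s)-\Phi_{s-t}u(t)\|_2\le t^{-K}\quad(t\le s\le t+1).
\]
Then $w(t)=\Phi_{-t}u(t)$ satisfies $\|w(t)-w_*\|_{Z_6}\le1/t_0$, and $\|u(t)-\Phi_tw(s)\|_2\le1/t$ for all $s\ge t$.
\end{proposition}
\begin{proof}
Consider one step. Let $s\ge t_0$, and let $w\in\Sc$ satisfy
\[
\|w-w_*\|_{Z_6}\le\varrho/2,\qquad\|\Phi_sw\|_{7,s}\le C,\qquad\|u(s)-\Phi_sw\|_2\le Cs^{-K}.
\]
For $\lambda\in[0,1]$ put $w_\lambda=\Phi_{-s}\big((1-\lambda)\Phi_sw+\lambda u(s)\big)$. By Lemma \ref{apriori}(i), $\|w_\lambda\|_{Z_7}\le Cs^7$. As long as $\|w_\lambda-w_*\|_{Z_6}\le\varrho$, Theorem \ref{stab} and \eqref{interp} give
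\[
\|w_\lambda-w\|_2\le Cs^{1-\theta K},\qquad\|w_\lambda-w\|_{Z_6}\le Cs^{-3}.
\]
By continuity these bounds hold up to $\lambda=1$, where $w_1=w(s)$.

Apply this first to $w=w_*$, $s=t_0$, and then to $w=w(t)$ along steps of length at most one. Summation gives the first claim, and also $\|w(s)-w(t)\|_2\le Ct^{2-\theta K}$ for all $s\ge t$. The second claim follows from Theorem \ref{stab}, since $\theta^2K=200$.
\end{proof}

\section{Solitary waves}
Let $0<a<\sqrt c$, and let $U_c(t)$ be the propagator of $\zeta_t=6(Q_c^0(x-ct)\zeta)_x-\zeta_{xxx}$. There is a bounded projection $P$ of $L^2(\E^{2ax}dx)$ onto the span of $\partial_xQ_c^0$ and $\partial_cQ_c^0$ such that
\begin{equation}\label{PW}
\|\E^{ax}U_c(t)(1-P)\zeta\|_2\le C\E^{a^3t}\|\E^{ax}\zeta\|_2,\qquad t\ge0 .
\end{equation}
This goes back to \cite{PW}; for the stated rate see \cite[Thm.~1.2]{Mi}. The symbol of $-(\partial_x-a)^3$ has real part $a^3-3a\xi^2$. So in weighted spaces the Airy flow gains one derivative at the cost of a factor $t^{-1/2}$. By Duhamel's formula the same holds, on bounded time intervals, for the other propagators below. In particular \eqref{PW} also holds in $H^1$.

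We need a version of the nonlinear result of \cite{PW} for several waves and with forcing. Write $[u]_{s,t}=\|\E^{a(x-\beta t)}u\|_{H^s}$.

\begin{lemma}\label{train}
Let $N\ge0$, $0<\beta<c_1^*<\dots<c_N^*$ and $x_j^*\in\R$. For every small $a>0$, and then every small $\gamma>0$, there are $\eta_0,C>0$ with the following property. Let $\eps\le\eta_0$ and $\E^{-\gamma t_0}\le\eta\le\eta_0$, and put $\eta(t)=\eta\E^{-\gamma(t-t_0)}$. Let $q$ be an $\Sc_a$-valued solution of \eqref{forced} for $t_0\le t\le t_1\le\infty$ such that
\begin{enumerate}[(a)]
\item $\big[q(t_0)-\sum_jQ_{c_j^*}(\cdot-c_j^*t_0-x_j^*)\big]_{1,t_0}\le\eta$,
\item $[h(t)]_{1,t}\le\eta(t)$,
\item $|q(x,t)|\le\eta_0$ for $x\le\beta t$.
\end{enumerate}
Then there are constants $c_j,x_j$ within $C\eta$ of $c_j^*,x_j^*$ such that
\[
r=q-\sum_jQ_{c_j}(\cdot-c_jt-x_j)\qquad\text{satisfies}\qquad[r(t)]_{1,t}\le C\eta(t).
\]
The remainder $r$ solves \eqref{forced} with a forcing $h_r$. If $[h(t)]_{s,t}\le A\eta(t)$ for an integer $s\ge1$, then
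\begin{equation}\label{smooth}
[r(t)]_{s,t}+\|\cosh(a(x-\beta t))(h_r-h)\|_{H^{s-1}}\le C_{s,A}\,\eta(t),\qquad t\ge t_0+1 .
\end{equation}
For $s\le16$ the constant is independent of $g$.
\end{lemma}
\begin{proof}
For parameters near $c_j^*,x_j^*$ write $S=\sum S_j$ for the train, and put $\mathcal I=f(S)-\sum f(S_j)$. This function and its derivatives are $O(\E^{-\mu(t+|x|)})$ for some $\mu>0$. So for small $a$ we have $4a<\sqrt\beta$ and
\begin{equation}\label{inter}
\|\cosh(a(x-\beta t))\mathcal I\|_{H^s}\le C_s\E^{-at}.
\end{equation}
Let $\tau$ be a large constant, fixed below. Take $\gamma\le a$ with $\E^{-\gamma\tau}\ge\frac12$, and put $s_k=t_0+k\tau$. On $[s_k,s_{k+1}]$ we use a train $S^k$ with constant parameters, starting from $c_j^*,x_j^*$. Put $\zeta=q-S^k$ and $n_k=[\zeta(s_k)]_{1,s_k}$. We show by induction that $n_k\le C\eta(s_k)$ and that the parameters have moved by at most $C\eta$. Below, $o(1)$ refers to $\eta_0\to0$, which forces $t_0\to\infty$.

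Let $y_j$ be the centre of $S_j^k$ at time $s_k$. Put $\Sigma_j=Q^0_{c_j^*}(x-y_j-c_j^*(t-s_k))$ and $\Sigma=\sum\Sigma_j$. Then
\[
\zeta_t=6(\Sigma\zeta)_x-\zeta_{xxx}+(\mathcal N+\mathcal I)_x+h,\qquad\mathcal N=f(S^k+\zeta)-f(S^k)-6\Sigma\zeta .
\]
For $x\le\beta t$ we have $\zeta=o(1)$ by (c), and for $x\ge\beta t$ we have $|\zeta|\le C[\zeta]_{1,t}$. So $[\mathcal N]_{1,t}=o(1)[\zeta]_{1,t}$ while $[\zeta]_{1,t}=o(1)$. Let $U$ be the propagator of the linear part. Duhamel's formula and continuity give $[\zeta(t)]_{1,t}\le C(n_k+\eta(s_k))$ on the interval, and
\[
[\zeta(s_{k+1})-U\zeta(s_k)]_{1,s_{k+1}}\le o(1)n_k+C\eta(s_k).
\]

If $N=0$, then $U$ is the Airy flow and \eqref{contr} below is immediate. Otherwise take a partition of unity $\chi_1,\dots,\chi_N$ whose transitions have unit width and lie midway between the $y_j$. Let $U_j$ be the propagator with $\Sigma_j$ in place of $\Sigma$, and write $\|u\|_{(a)}=\|\E^{ax}u\|_{H^1}$. For $i>j$,
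\[
\|\Sigma_iU_j\chi_j\zeta(s_k)\|_{(a)}\le C\E^{-ay_i/2}\|\chi_j\zeta(s_k)\|_{(3a/2)}=o(1)\|\zeta(s_k)\|_{(a)} .
\]
For $i<j$ the same holds with the weight $a/2$. So $U\zeta(s_k)$ equals $\sum_jU_j\chi_j\zeta(s_k)$ up to $o(1)\|\zeta(s_k)\|_{(a)}$. By \eqref{PW}, at time $s_{k+1}$ this sum is
\[
\sum_j(\lambda_j\partial_y+\mu_j\partial_c)Q_c^0(x-y)\Big|_{c=c_j^*,\ y=y_j+c_j^*\tau},\qquad|\lambda_j|+|\mu_j|\le C\E^{-a(y_j-\beta s_k)}n_k,
\]
plus a term of norm at most $C_0\E^{a^3\tau}\|\zeta(s_k)\|_{(a)}$. Here $C_0$ is independent of $\tau$, and we fix $\tau$ so that $C_0\E^{(a^3-a\beta)\tau}\le\frac18$.

Define $S^{k+1}$ by adding $\mu_j$ to the speeds and $\lambda_j$ to the centres at time $s_{k+1}$. By Taylor's formula this removes the displayed sum up to $o(1)n_k$. Thus
\begin{equation}\label{contr}
n_{k+1}\le\tfrac14n_k+C\eta(s_k).
\end{equation}
Since $y_j-\beta s_k$ grows linearly in $s_k$, the parameters $c_j,x_j$ change by at most $Cn_k$. This closes the induction.

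Let $S$ be the last train, or the limit of the $S^k$. For $t\le s_{k+1}$ we have $[S^{k+1}-S^k]_{1,t}\le C(1+s_{k+1}-t)n_k$. Summing over these $k$ gives $[r]_{1,t}\le C\eta(t)$.

As $r$ is bounded, Moser's inequality on unit intervals gives $[f(S+r)-f(S)]_{s,t}\le C_s[r]_{s,t}$. The weighted energy estimate therefore reads
\[
\frac d{dt}[r]_{s,t}^2+a[r]_{s+1,t}^2\le C_{s,A}\big([r]_{s,t}^2+\eta(t)^2\big).
\]
Iterating it on time intervals of length $1/s$ bounds $[r]_{s,t}$. Finally,
\[
h_r-h=\partial_x\big(\mathcal I+f(S+r)-f(S)-f(r)\big),
\]
and $f(S+r)-f(S)-f(r)$ is $Sr$ times a smooth function of $S$ and $r$. The train $S$ and its derivatives are $O(\E^{2a(x-\beta t)})$ for $x\le\beta t$. With \eqref{inter} this proves \eqref{smooth}.
\end{proof}

\section{Main result}
\begin{theorem}\label{main}
Let $b>0$, and let $\mathcal K$ be a bounded subset of $\Sc_b$. There is an $\eps>0$ such that the following holds for every $g$ satisfying \eqref{g} and every solution of \eqref{gkdv} with $q(0)\in\mathcal K$.
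\begin{enumerate}[(i)]
\item There are $N\ge0$, speeds $0<c_1<\dots<c_N$, shifts $x_j$, and $w_+\in Z_6$ with $L(w_+)\ge0$, such that $\|\Phi_tw_+\|_\infty=O(t^{-1/20})$ and, with $m=6$,
\begin{equation}\label{result}
\Big\|q(t)-\sum_{j=1}^NQ_{c_j}(\cdot-c_jt-x_j)-\Phi_tw_+\Big\|_{Z_m}=O(t^{-m}),\qquad t\to\infty .
\end{equation}
\item For each $m\ge6$ there is an integer $p_m$, depending only on $m$, such that $w_+\in Z_m$ and \eqref{result} holds if in addition $g(u)=O(u^{p_m})$ at zero.
\item The same is true if $\mathcal K$ is a small neighbourhood of any $q_*\in\Sc_b$. If $L(q_*)$ has $N_*$ eigenvalues, then $N\in\{N_*,N_*+1\}$. If $q_*$ is nonresonant, then $N=N_*$ and $w_+$ is nonresonant.
\end{enumerate}
\end{theorem}

Only the values of $g$ on a bounded interval matter. So the theorem applies to all small multiples of any fixed smooth $g=O(u^p)$.

\begin{corollary}
Let $g$ be smooth with $g(u)=O(u^p)$ at zero, not necessarily small. Then \textup{(i)} and \textup{(ii)} hold, with $N\le1$, for all $q(0)$ in a neighbourhood of zero in $\Sc_b$.
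\end{corollary}
\begin{proof}
Small solutions stay small in $H^1$, so we may assume that $g$ has compact support. Rescale with a large $\lambda$ to obtain \eqref{g}, and apply (iii) with $q_*=0$.
\end{proof}

\subsection{The remainder}
We first study what is left when the solitary waves of Lemma \ref{train} have been subtracted.

\begin{proposition}\label{rem}
Let $w_*\in\Sc$ with $L(w_*)\ge0$, let $a,\beta,\gamma,M>0$, and let $t_0$ be large in terms of these. Let $r$ be an $\Sc_a$-valued solution of \eqref{forced} for $t_0\le t\le t_*\le\infty$ with
\begin{gather}
\|r(t_0)-\Phi_{t_0}w_*\|_2\le t_0^{-K},\qquad\|r(t_0)\|_{7,t_0}\le M,\label{hyp1}\\
[r(t)]_{1,t}\le M,\qquad\|\cosh(a(x-\beta t))h(t)\|_{H^{15}}\le M\E^{-\gamma t}.\label{hyp2}
\end{gather}
Then $\|r(t)\|_\infty\le Ct_0^{-\delta}$. Moreover,
\begin{equation}\label{concl}
\|\zeta(t)\|_\infty\le t^{-\delta},\qquad\|\Phi_{-t}u(t)-w_*\|_{Z_6}\le1/t_0
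\end{equation}
for one of the following two choices:
\begin{enumerate}[(A)]
\item $\zeta=u=r$, for all $t\ge t_0$;
\item $\zeta=r-Q_c(\cdot-ct-x_0)$ and $u=\zeta+Q^0_c(\cdot-ct-x_0)$, for all $t>t_1$, with some $t_1<t_*$, $x_0\in\R$ and $0<c\le C/t_0$.
\end{enumerate}
Case \textup{(A)} holds if no potential within $1/t_0$ of $w_*$ in $Z_6$ has an eigenvalue.
\end{proposition}
\begin{proof}
All constants are independent of $t_0$ and $t_*$.

\emph{Step 1: the alternative.} By Theorem \ref{decay} and \eqref{hyp1}, $\|r(t_0)\|_\infty\le Ct_0^{-\alpha}$. Let $[t_0,t_1]$ be the largest interval on which $\|r(t)\|_\infty\le t^{-\delta}$. There $\|r(t)\|_{7,t}\le C$ by Lemma \ref{apriori}(ii). Also $r$ solves the KdV equation up to $g(r)_x+h$, which is $O(t^{-K-1})$ in $L^2$ by the choice of $p$. By Lemma \ref{apriori}(iii), Proposition \ref{shadow} applies to $r$. If $t_1=t_*$, we are in case (A).

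Otherwise $\|r(t_1)\|_\infty=t_1^{-\delta}$. By Theorem \ref{decay}, the potential $w_1=\Phi_{-t_1}r(t_1)$ then has an eigenvalue $-\kappa^2$, with
\begin{equation}\label{kappa}
2\kappa^2=t_1^{-\delta}+O(t_1^{-\alpha}).
\end{equation}
Since $\kappa^2\le\|w_1-w_*\|_\infty\le C/t_0$, we get $\sqrt{t_1}\ge t_0$. Proposition \ref{shadow} gives $\|r(t)-\Phi_tw_1\|_2\le1/t$. As $2\delta<\alpha/2$, Theorem \ref{decay} yields
\begin{equation}\label{shape}
\|r(t)-Q^0_{4\kappa^2}(\cdot-y(t))\|_\infty\le Ct^{-\alpha},\qquad\dot y\ge3\kappa^2,\qquad\sqrt{t_1}\le t\le t_1 .
\end{equation}
In particular $|r|\ge\kappa^2/2$ for $|x-y|\le1/\kappa$. With $\|r\|_{7,t}\le C$ this implies
\begin{equation}\label{position}
|y(t)|\le C\kappa^{-3/14}t .
\end{equation}

\emph{Step 2: the region ahead of the new soliton.} On $[\sqrt{t_1},t_1]$ put $\chi=\E^{\kappa(x-y(t))}$ and $W=\int\chi r^2$. By \eqref{hyp2} and \eqref{position},
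\[
W(t)\le C\E^{C\sqrt\kappa\,t},\qquad\int\chi h^2\le C\E^{-\gamma t}.
\]
By \eqref{shape}, $\int\chi|r|^3\le Ct^{-\alpha}W+C$. So \eqref{kato} gives $\dot W\le-\kappa^3W+C$. Since $\kappa^3t_1$ is much larger than $\sqrt{t_1}$, we obtain
\begin{equation}\label{W}
W(t_2)\le C\kappa^{-3},\qquad t_2=t_1/2 .
\end{equation}

\emph{Step 3: rescaling.} Take the constants $\tilde a\le\frac18$, $\tilde\gamma$, $\tilde\eta_0$ of Lemma \ref{train} for $N=1$, $c_1^*=4$, $x_1^*=0$, with $2$ in place of $\beta$. Fix a small $\tilde\eta\le\tilde\eta_0$ and then a large starting time $\sigma$. Put
\[
\tilde r=\kappa^{-2}r,\qquad\tilde t=\sigma+\kappa^3(t-t_2),\qquad\tilde x=4\sigma+\kappa(x-y(t_2)).
\]
Then $\tilde r$ solves \eqref{forced} with $\eps\le\kappa^{2p-4}$ and forcing $\kappa^{-5}h$. The line $\tilde x=2\tilde t$ becomes
\[
x=\xi(t):=y(t_2)-2\sigma/\kappa+2\kappa^2(t-t_2).
\]

We check the hypotheses of Lemma \ref{train}. Let $z=\tilde r(\sigma)-Q_4^0(\cdot-4\sigma)$. By \eqref{shape} and \eqref{W},
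\[
\|z\|_\infty\le C\kappa^{-2}t_1^{-\alpha},\qquad\|\E^{\tilde x/2}z\|_2\le C\kappa^{-3},\qquad\|z\|_{H^3}\le C\kappa^{-5}.
\]
On unit intervals $\|z\|_{H^1}^3\le C\|z\|_\infty\|z\|_2\|z\|_{H^3}$. Hence $\|\E^{\tilde a\tilde x}z\|_{H^1}^3\le Ct_1^{5\delta-\alpha}$. Since $5\delta<\alpha$, this gives (a). By \eqref{hyp2} and \eqref{position}, the weighted $H^{15}$ norm of the rescaled forcing is at most $C\kappa^{-20}\E^{-\gamma t/2}$. This gives (b), also with $s=15$. Condition (c) reads
\begin{equation}\label{behind}
|r(x,t)|\le\tilde\eta_0\kappa^2,\qquad x\le\xi(t).
\end{equation}
On $[t_2,t_1]$ it holds with $\tilde\eta_0/2$, by \eqref{shape}, because $y-\xi\ge2\sigma/\kappa$ and $\sigma$ is large.

Let $[t_2,t_3]$ be the largest interval on which \eqref{behind} holds, so $t_3>t_1$. Apply Lemma \ref{train} there. It gives a speed $c$ with $|c/\kappa^2-4|\le\frac12$ and a centre $Y(t)=ct+x_0$ with $\kappa(Y-\xi)\ge\tilde t$. Define $\zeta$ and $u$ as in (B), and let $h_\zeta$ be the forcing of $\zeta$. For $t\ge t_1$ we have $\tilde t-\sigma\ge t^{1-2\delta}$, so the exponential decay absorbs all powers of $\kappa$ and $t$. On $[t_1,t_3]$ we conclude that
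\begin{equation}\label{tiny}
\sup_{x\ge\xi}|\zeta|+\sup_{x\le\xi}\big(|Q_c|+|Q_c^0|\big)+\|Q_c^0\zeta\|_{H^1}+\|h_\zeta\|_{Z_7}\le\E^{-\sqrt t},
\end{equation}
where the profiles are centred at $Y$. By \eqref{position}, both profiles are bounded in $\|\cdot\|_{7,t}$.

\emph{Step 4: closing the estimates.} By \eqref{shape} and \eqref{tiny}, $\|\zeta(t_1)\|_\infty\le Ct_1^{-\alpha}$. Consider an interval $[t_1,t_4]\subset[t_1,t_3]$ on which $\|\zeta(t)\|_\infty\le t^{-\delta}$. There Lemma \ref{apriori}(ii) bounds $\|\zeta\|_{7,t}$, and hence $\|u\|_{7,t}$. Moreover,
\[
u_t-6uu_x+u_{xxx}=g(\zeta)_x+h_\zeta-6(Q_c^0\zeta)_x=O(t^{-K-1})\quad\text{in }L^2 .
\]
Extend $u$ by $r$ to $[t_0,t_1]$. By \eqref{smallQ} and \eqref{kappa}, its jump at $t_1$ is $O(t_1^{-K-1})$ in $L^2$. So Proposition \ref{shadow} applies on $[t_0,t_4]$, which gives the second bound in \eqref{concl}.

By Theorem \ref{decay}, $u(t)=\Pi+O(t^{-\alpha})$ uniformly, where $\Pi$ is zero or a KdV soliton profile. By \eqref{tiny}, $|\Pi(\xi)|\le Ct^{-\alpha}$, while $|\Pi(Y)|\ge\kappa^2$ is larger. Since $|\Pi|$ is unimodal and $\xi<Y$, it is increasing on $(-\infty,\xi]$. Thus $u=O(t^{-\alpha})$ for $x\le\xi$, and \eqref{tiny} gives $\|\zeta(t)\|_\infty\le Ct^{-\alpha}$.

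This improves the assumed bound on $\zeta$, so by continuity we may take $t_4=t_3$. It also shows that $|r|\le Ct_1^{-\alpha}$ for $x\le\xi$, which improves \eqref{behind}. Hence $t_3=t_*$, and we are in case (B).
\end{proof}

\subsection{Proof of Theorem \ref{main}}
By compactness it suffices to work near a fixed $q_*\in\Sc_b$. Take $c_j^*,x_j^*,\beta,w_*,r_*$ from Lemma \ref{reference}. Choose $a<b$ and $\gamma$ so small that Lemma \ref{train} applies and both quantities in Lemma \ref{reference} are $o(\E^{-\gamma t})$. Fix a large $t_0$ and put $\eta=\E^{-\gamma(t_0-1)}$.

By Lemma \ref{reference} and Theorem \ref{decay}, $\Phi_tq_*=O(t^{-\alpha})$ for $x\le\beta t$. Now choose $\eps\le\eta$ and the neighbourhood of $q_*$ so small that
\begin{itemize}
\item hypothesis (a) of Lemma \ref{train} holds at time $t_0-1$,
\item hypothesis (c) holds on $[t_0-1,t_0]$ with $\eta_0/2$,
\item $\|q(t_0)-\Phi_{t_0}q_*\|_{Z_7}\le\eta$.
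\end{itemize}
Let $[t_0-1,t_*]$ be the largest interval on which (c) holds, and apply Lemma \ref{train} there with $h=0$. The remainder $r$ satisfies \eqref{hyp2} by \eqref{smooth}. It satisfies \eqref{hyp1} because $\|r(t_0)-r_*(t_0)\|_2\le Ct_0\eta$. In both, $M$ is independent of $t_0$. Proposition \ref{rem} gives $\|r\|_\infty\le Ct_0^{-\delta}$, which improves (c). Hence $t_*=\infty$.

Take $\zeta$ and $u$ from Proposition \ref{rem}. Then $q-\zeta$ is a sum of $N_*$ or $N_*+1$ solitary waves with distinct speeds. From now on constants may depend on the solution. By \eqref{smooth}, used twice in case (B), the forcing of $\zeta$ decays exponentially in every $Z_n$. So Lemma \ref{apriori}(ii) bounds $\|\zeta\|_{n,t}$ and $\|u\|_{n,t}$ for every $n$.

Choose $p_m\ge p$ so that $K'=\delta(p_m-1)$ satisfies $\theta^2K'\ge3(m+2)^2$. We can take $p_6=p$. If $g(u)=O(u^{p_m})$, then both $\zeta$ and $u$ solve the KdV equation up to $O(t^{-K'})$ in $L^2$. Put $w(t)=\Phi_{-t}u(t)$. By \eqref{concl}, Theorem \ref{stab} and Lemma \ref{apriori},
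\[
\|w(s)-w(t)\|_2\le Ct^{1-\theta K'}\quad(t\le s\le t+1),\qquad\|w(t)\|_{Z_{m+2}}\le Ct^{m+2}.
\]
By \eqref{interp} the increments are summable in $Z_{m+1}$, so $w(t)$ is bounded there.

Put $\hat w=w$ in case (A) and $\hat w=\Dc w$ in case (B). In case (B), Lemma \ref{removal}(ii) applies to $u$ with $c'=3\kappa^2$, by the exponential decay obtained in Step 3. So in both cases, for large $t$, the potentials $\hat w(t)$ are bounded in $Z_{m+1}$ and have at most one eigenvalue, and $\|\zeta(t)-\Phi_t\hat w(t)\|_2$ decays exponentially. By Lemma \ref{apriori}(iii),
\[
\|\Phi_s\hat w(s)-\Phi_s\hat w(t)\|_2\le Ct^{-K'},\qquad t\le s\le t+1 .
\]
By Theorem \ref{stab}, $\hat w(t)$ converges in $L^2$ at the rate $t^{2-\theta K'}$ to some $w_+\in Z_{m+1}$. Apply Theorem \ref{stab} once more, to $\hat w(t)$ and $\hat w(s)$, and let $s\to\infty$. This gives
\[
\|\zeta(t)-\Phi_tw_+\|_2\le Ct^{3-3(m+2)^2}.
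\]
Both functions are $O(t^{m+1})$ in $Z_{m+1}$, so \eqref{interp} proves \eqref{result}.

In case (B) we have $L(\hat w(s))\ge0$. In case (A) we have $L(\hat w(s))\ge-s^{-\delta}$ by isospectrality. Hence $L(w_+)\ge0$. Theorem \ref{decay}, applied to $\hat w(s)$ with $s\to\infty$, gives the decay of $\Phi_tw_+$.

Finally, let $q_*$ be nonresonant. Then so is $w_*$. The sign of the Wronskian at $k=0$ is stable under small changes in $Z_6$, so all potentials near $w_*$ are nonresonant and have no eigenvalue. We are then in case (A), and $w_+$ is nonresonant by \eqref{concl}. \qed

\section{Discussion}
Suppose $g$ vanishes to infinite order at zero. By Theorem \ref{main}(ii), $w_+$ is then a Schwartz function and the error in \eqref{intro} decays faster than any power. Behind the solitary waves, every asymptotic formula for Schwartz solutions of the KdV equation therefore transfers to \eqref{gkdv}. Near nonresonant data $w_+$ is nonresonant, so this includes the modulated elliptic wave of \cite{DVZ}.

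The order $p$ is large because Theorem \ref{stab} is only a H\"older estimate and the rate $t^{-1/20}$ is far from the expected $t^{-1/2}$. We have not tried to optimize either. Cubic and quartic perturbations would require sharp estimates in the collisionless shock region, and are beyond the present method.

For the steplike data of \cite{P} the elliptic wave does not decay. One then expects the perturbation to change its modulation at leading order, so that no exact KdV solution can serve for comparison. Whether this wave persists for all time remains open.

\appendix
\section{Uniformity of weighted Sobolev bounds}
We prove Lemma \ref{apriori}. Part (iii) is the usual $L^2$ energy estimate for a difference.

The KdV equation has conserved functionals $E_s(u)=\|\partial_x^su\|_2^2+P_s(u)$, with $P_0=0$. For $s\ge1$ and bounded $u$, both $P_s$ and its differential on $H^{s-1}$ are bounded in terms of $\|u\|_{H^{s-1}}$. In (ii), $\frac d{dt}E_s(u)$ is the differential of $E_s$ applied to $g(u)_x+h$. The standard commutator and Moser estimates, together with $\|u\|_\infty^{p-2}\le t^{-2}$, give
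\[
\Big|\frac d{dt}E_s(u)\Big|\le C(\|u\|_{H^{s-1}})\Big(t^{-2}(1+\|u_x\|_\infty)+\|h\|_{H^s}\Big)\big(1+\|u\|_{H^s}^2\big).
\]
Also $\frac d{dt}\|u\|_2\le\|h\|_2$. As long as $\|u_x\|_\infty\le M+\sqrt t$, induction on $s$ and Gronwall's inequality give $\|u\|_{H^{2n}}\le C$. For large $t_0$ this recovers the bound on $u_x$, which therefore holds throughout.

Put $Y=\|\jb x^nu\|_2$. Interpolation on unit intervals and H\"older's inequality give
\[
\int\jb x^{2n-1}(u^2+u_x^2)\le CY^{2-1/n}\|u\|_{H^{2n}}^{1/n}.
\]
By \eqref{kato}, $|\dot Y|\le CY^{1-1/n}+\|h\|_{Z_n}$, so $Y\le Ct^n$. This proves (ii). The same argument with $g=h=0$, in either time direction, proves (i).

\section{The soliton region}
\begin{proof}[Proof of Lemma \ref{removal}]
(i) Choose $x_0$ large in terms of the bound on $u$. For $\pm x\ge x_0$ the Volterra equations give $\varphi=\nu_\pm\E^{-\kappa|x|}\phi_\pm$, with $\frac12\le\phi_\pm\le2$ and $\phi_\pm'$ bounded in $Z_n$ on the half-line. The normalization and the equation on $[-x_0,x_0]$ bound $\nu_\pm$ above and below. For $x\le x_0$ the integral $\int_x^\infty\varphi^2$ is thus bounded below, and the claim follows there. For $x\ge x_0$ we have $\Dc u=u-2(\log\Theta)''$, where
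\[
\Theta(x)=\int_0^\infty\E^{-2\kappa s}\phi_+(x+s)^2\,ds .
\]
Here $\Theta$ is bounded above and below, and $\Theta'$ and $\Theta''=2\kappa\Theta'-2\phi_+\phi_+'$ are bounded in $Z_n$.

(ii) Let $\varphi_0$ be the normalized eigenfunction of $L(Q)$. Then $\|(L(u)+c/4)\varphi_0\|_2$ is exponentially small. By the spectral assumption, so are $\kappa^2-c/4$ and $\|\varphi-\varphi_0\|_{H^1}$. Hence $\Dc u-u$ is exponentially small in $L^2(-\infty,c't)$, as is $Q$. By \eqref{trace}, up to exponentially small terms,
\[
\int_{c't}^\infty(\Dc u)^2=\int_{c't}^\infty u^2-\|Q\|_2^2=0 .
\]
Since $u-Q$ is also exponentially small on $(c't,\infty)$, the claim follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{reference}]
By Dyson's formula \cite{Dy}, $\Phi_tq_*=-2\partial_x^2\log\det(1+F_d+F_c)$ on $L^2(0,\infty)$. Here $F_d\ge0$ is the finite rank part of the Marchenko operator, and $F_c$ has kernel
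\[
\frac1{2\pi}\int_\R R(k)\E^{2\I\vartheta}\E^{\I k(y+z)}\,dk .
\]
Because $q_*$ decays exponentially on the right, $R$ extends to a bounded analytic function on a strip above $\R$. Move the contour to $\operatorname{Im}k=\mu$, with $\mu$ small and $16\mu^2\le\beta$. Then $F_c$ is an absolutely convergent integral of rank one operators. For $t\ge1$ and $x\ge\beta t/2$ its trace norm is at most $C\E^{8\mu^3t-2\mu x}\le C\E^{-\mu x}$.

Since $\|(1+F_d)^{-1}\|\le1$, dropping $F_c$ changes $\log\det$ by $O(\E^{-\mu x})$ in this region, for large $t$. What remains gives an exact multi-soliton solution. The latter is a sum of solitons $Q^0_{c_j^*}(x-c_j^*t-x_j^*)$, up to an error that is exponentially small in $x$ for $x\ge\beta t/2$. All derivatives of these solutions are bounded. By interpolation, $r_*$ and $\partial_xr_*$ are $O(\E^{-\mu'x})$ for $x\ge\beta t/2$, with some $\mu'>0$. For $x\le\beta t/2$ the weight $\E^{a(x-\beta t)}$ is at most $\E^{-a\beta t/2}$. This proves the first claim for $a<\mu'$.

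Now apply Lemma \ref{removal}(ii) $N_*$ times, each time to the fastest remaining soliton. This gives the second claim with $w_*=\Dc^{N_*}q_*$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AS} M.~J. Ablowitz and H. Segur, \emph{Asymptotic solutions of the Korteweg--de Vries equation}, Stud. Appl. Math. 57 (1977).
\bibitem{CD} F. Calogero and A. Degasperis, \emph{Spectral Transform and Solitons I}, North-Holland, 1982.
\bibitem{CLT} G. Chen, J. Liu and Y. Tian, \emph{Long time asymptotics of a perturbed modified KdV equation}, arXiv:2504.19800.
\bibitem{D} P. Deift, \emph{Some open problems in random matrix theory and the theory of integrable systems}, arXiv:0712.0849.
\bibitem{DT} P. Deift and E. Trubowitz, \emph{Inverse scattering on the line}, Comm. Pure Appl. Math. 32 (1979).
\bibitem{DVZ} P. Deift, S. Venakides and X. Zhou, \emph{The collisionless shock region for the long-time behavior of solutions of the KdV equation}, Comm. Pure Appl. Math. 47 (1994).
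\bibitem{DZ} P. Deift and X. Zhou, \emph{A steepest descent method for oscillatory Riemann--Hilbert problems}, Ann. of Math. 137 (1993).
\bibitem{DZp} P. Deift and X. Zhou, \emph{Perturbation theory for infinite-dimensional integrable systems on the line. A case study}, Acta Math. 188 (2002).
\bibitem{Dy} F.~J. Dyson, \emph{Fredholm determinants and inverse scattering problems}, Comm. Math. Phys. 47 (1976).
\bibitem{ES} W. Eckhaus and P. Schuur, \emph{The emergence of solitons of the Korteweg--de Vries equation from arbitrary initial conditions}, Math. Methods Appl. Sci. 5 (1983).
\bibitem{EGKT} I. Egorova, Z. Gladka, V. Kotlyarov and G. Teschl, \emph{Long-time asymptotics for the Korteweg--de Vries equation with step-like initial data}, Nonlinearity 26 (2013).
\bibitem{GPR} P. Germain, F. Pusateri and F. Rousset, \emph{Asymptotic stability of solitons for mKdV}, Adv. Math. 299 (2016).
\bibitem{GT} F. Gesztesy and G. Teschl, \emph{On the double commutation method}, Proc. Amer. Math. Soc. 124 (1996).
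\bibitem{GrT} K. Grunert and G. Teschl, \emph{Long-time asymptotics for the Korteweg--de Vries equation via nonlinear steepest descent}, Math. Phys. Anal. Geom. 12 (2009).
\bibitem{IKT} M. Ifrim, H. Koch and D. Tataru, \emph{Dispersive decay of small data solutions for the KdV equation}, arXiv:1901.05934.
\bibitem{KM} V.~I. Karpman and E.~M. Maslov, \emph{Perturbation theory for solitons}, Sov. Phys. JETP 46 (1977).
\bibitem{K} T. Kato, \emph{On the Cauchy problem for the (generalized) Korteweg--de Vries equation}, Adv. Math. Suppl. Stud. 8 (1983).
\bibitem{MM} Y. Martel and F. Merle, \emph{Asymptotic stability of solitons of the gKdV equations with general nonlinearity}, Math. Ann. 341 (2008).
\bibitem{MMT} Y. Martel, F. Merle and T.-P. Tsai, \emph{Stability and asymptotic stability in the energy space of the sum of $N$ solitons for subcritical gKdV equations}, Comm. Math. Phys. 231 (2002).
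\bibitem{Mi} T. Mizumachi, \emph{Asymptotic stability of $N$-solitons of the FPU lattices}, arXiv:0906.1320; Arch. Ration. Mech. Anal. 207 (2013).
\bibitem{MP} C. Mu\~noz and G. Ponce, \emph{Breathers and the dynamics of solutions to the KdV type equations}, arXiv:1803.05475.
\bibitem{PW} R.~L. Pego and M.~I. Weinstein, \emph{Asymptotic stability of solitary waves}, Comm. Math. Phys. 164 (1994).
\bibitem{P} M. Piorkowski, \emph{Parametrix problem for the Korteweg--de Vries equation with steplike initial data}, arXiv preprint (2019).
\bibitem{T} T. Tao, \emph{Scattering for the quartic generalised Korteweg--de Vries equation}, J. Differential Equations 232 (2007).
\bibitem{ZF} V.~E. Zakharov and L.~D. Faddeev, \emph{Korteweg--de Vries equation: a completely integrable Hamiltonian system}, Funct. Anal. Appl. 5 (1971).
\end{thebibliography}
\end{document}
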